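\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Var}{Var}

\title{On the Spectral Gap of Conservative Gibbs Samplers on Arbitrary Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We place spins $x_1,\dots,x_n\in\R^d$ with a fixed sum on the vertices of a weighted graph $G$, and let each pair of neighbors be resampled from its conditional law. We show that if the single-spin potential is a bounded perturbation of a convex function, then the spectral gap of this Gibbs sampler lies between $c\lambda(G)$ and $\lambda(G)/2$, where $\lambda(G)$ is the spectral gap of the graph Laplacian. The constant $c>0$ depends only on $d$ and on the size of the perturbation. In particular, it does not depend on the graph, the convex function, or the value of the sum, and no smoothness or growth condition is needed. Comparisons of this kind were known for real spins with a convex potential on a path, and for special laws, such as the gamma laws, on general graphs. We also show that for any exchangeable pair dynamics, a gap on the complete graph transfers to every graph with the loss of an absolute constant.
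\end{abstract}

\maketitle

\section{Introduction}

A weighted graph $G$ on $[n]=\{1,\dots,n\}$, $n\ge2$, is a collection of edge weights $a_{ij}=a_{ji}\ge0$, $i\neq j$. Its {\it Laplacian} acts on $\R^n$ by $(L\xi)_i=\sum_j a_{ij}(\xi_i-\xi_j)$. We write $\lambda(G)$ for the second smallest eigenvalue of $L$, which is positive exactly when $G$ is connected.

Now attach a spin $x_i\in\R^d$ to each vertex. Given a weight function $w:\R^d\to[0,\infty)$ and a mean spin $u\in\R^d$, the {\it canonical ensemble} $\nu_{n,u}$ is the probability measure on $\{x_1+\dots+x_n=nu\}$ with density proportional to $w(x_1)\cdots w(x_n)$. In the {\it conservative Gibbs sampler}, each pair $(x_i,x_j)$ is replaced, at rate $a_{ij}$, by a sample from its conditional law given all the other spins. Denote the corresponding conditional expectation by $E_{ij}$, and put $D_{ij}=I-E_{ij}$. The spectral gap of the sampler is
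\begin{equation}\label{eq:gap}
\gap(G,w,u):=\inf_f\frac{\sum_{i<j}a_{ij}\|D_{ij}f\|^2}{\Var(f)},
\end{equation}
where $f$ ranges over the non-constant functions in $L^2(\nu_{n,u})$.

On average, an update replaces both spins by their midpoint. Consequently, if $L\xi=\lambda(G)\xi$, $\sum_i\xi_i=0$ and $e\in\R^d$, then $f(x)=\sum_i\xi_i\,e\cdot x_i$ satisfies $\sum_{i<j}a_{ij}D_{ij}f=\frac12\lambda(G)f$. This gives
\begin{equation}\label{eq:upper}
\gap(G,w,u)\le\tfrac12\lambda(G).
\end{equation}
The problem we study is whether \eqref{eq:upper} has the right order, that is, whether a nonlinear observable can relax much more slowly than the linear ones. For the interchange process, the analogous question was Aldous' conjecture, proved by Caputo, Liggett and Richthammer \cite{CLR}. A version for zero-range processes is due to Hermon and Salez \cite{HS}.

For the Gibbs sampler there are three lines of work. On the {\it complete graph}, the gap was found for Kac's walk and for exponential spins in \cite{Jan,CCL,GF}. Caputo \cite{Cap08} gave a sufficient condition in terms of three spins, and Sasada \cite{Sas} carried it over to boxes in the lattice. This condition has to be verified separately for each model; see \cite{DS} for a recent instance. On the {\it path}, Caputo, Labb\'e and Lacoin \cite{CLL} proved equality in \eqref{eq:upper} for real spins with a convex potential. Their proof rests on a monotonicity that is not available for vector spins, non-convex potentials, or general graphs. On {\it arbitrary graphs}, Kim, Quattropani and Sau \cite{KQS} compared the gap with that of a random walk when $w$ is a gamma density (the Kipnis--Marchioro--Presutti model). Caputo, Quattropani and Sau \cite{CQS} then showed that in this case the gap is attained by a polynomial of degree at most two. These two works use the fact that the generator preserves the degree of polynomials, which fails for general $w$.

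To our knowledge, the problem has remained open for general convex potentials on general graphs, even when $d=1$. We solve it in every dimension $d$, and for all bounded perturbations of convex potentials. This class includes double-well potentials and the uniform distribution on any convex body.

There is a parallel literature on the Ginzburg--Landau dynamics, in which $\|D_{ij}f\|^2$ is replaced by the mean of $|\nabla_if-\nabla_jf|^2$; see \cite{Cap03,MO,BM}. For convex potentials it is tied to the Kannan--Lov\'asz--Simonovits problem. Such Poincar\'e inequalities do not bound \eqref{eq:gap} from below, since the comparison between the two quadratic forms goes the other way.

\medskip
\noindent{\bf Dense random geometric graphs and the two-spin kernel.}
Our starting point is the work of Adhikari, Adler, Bobrowski and Rosenthal \cite{AABR} on the random geometric graph in the cube $[-1,1]^d$. At radius one, they identify its limiting spectrum with that of the operator that averages a function over the intersection of the cube with its translate by $x$. They analyze this operator in two steps. First, the linear functions are eigenfunctions, with eigenvalue $1/2$. Second, after the known eigenfunctions are removed, a Hilbert--Schmidt estimate confines the remaining eigenvalues to a smaller interval. Their motivation was Garland's method, which derives global information from such local spectra.

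If $w$ is the indicator of the cube, $n=3$ and $u=0$, then their operator is, up to the reflection $y\mapsto-y$, the conditional expectation of one spin given another. We carry out the same two steps for this conditional expectation, for all $n$ and all $w$ in our class. The passage from its spectrum to the gap on the complete graph is the induction of Carlen, Carvalho and Loss \cite{CCL}. For real spins, under smoothness and growth assumptions on the potential, the required spectral estimate was proved by Caputo \cite{Cap03}, and our expansion of the kernel follows his. Three ingredients are new: a tail estimate that uses nothing but convexity, a uniform bound for a fixed number of spins, and the passage from the complete graph to an arbitrary graph.

\section{Main results}

Fix $d\ge1$ and $b\ge0$. We denote by $\cW(d,b)$ the class of weights
\[
w=e^{-V-\psi}\,\one_{\cO},
\]
where $\cO\subset\R^d$ is a non-empty open convex set, $V:\cO\to\R$ is convex with $\int_\cO e^{-V}<\infty$, and $\psi$ is measurable with $|\psi|\le b$. We set $V=\infty$ outside $\cO$. Such a weight is bounded and integrable, so $\nu_{n,u}$ is well defined for all $n\ge2$ and $u\in\cO$.

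For $n\ge3$, let $p$ be the density of $x_1$ under $\nu_{n,u}$, and define the {\it two-spin operator} on $L^2(p)$ by
\[
\K_nf(x):=\E\big[f(x_2)\mid x_1=x\big].
\]

In words, our results are as follows. The linear observables determine the gap up to a constant factor. They also account for all of the spectrum of $\K_n$ that is of order $1/n$. Finally, the graph affects the gap only through $\lambda(G)$, for reasons that have nothing to do with convexity. We begin with the main theorem.

\begin{thm}\label{thm:main}
There is a constant $c=c(d,b)>0$ such that, for every $w\in\cW(d,b)$, every $u\in\cO$, and every weighted graph $G$ on $n\ge2$ vertices,
\[
c\,\lambda(G)\le\gap(G,w,u)\le\tfrac12\lambda(G).
\]
\end{thm}

\begin{remark}
One cannot hope for equality in general. For the complete graph with $a_{ij}=1/n$ we have $\lambda(G)=1$, while for exponential spins the gap is $(n+1)/(3n)$ \cite{GF,Cap08}.
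\end{remark}

The next theorem describes the two-spin operator.

\begin{thm}\label{thm:kernel}
There is a constant $C=C(d,b)$ such that the following holds for every $w\in\cW(d,b)$, $u\in\cO$ and $n\ge3$.
\begin{enumerate}
\item The constants are eigenfunctions of $\K_n$ with eigenvalue $1$, and the functions $x\mapsto e\cdot(x-u)$, $e\in\R^d$, are eigenfunctions with eigenvalue $-1/(n-1)$.
\item On the orthogonal complement of the affine functions, $\K_n$ has norm at most $Cn^{-3/2}$.
\end{enumerate}
\end{thm}

The third theorem is abstract. Here $S_n$ is the symmetric group and $\tau_{ij}$ is the transposition of $i$ and $j$.

\begin{thm}\label{thm:graph}
Let $S_n$ act orthogonally on a real Hilbert space $\cH$. Let $E_{ij}=E_{ji}$, $i\ne j$, be orthogonal projections on $\cH$ such that
\[
\pi E_{ij}\pi^{-1}=E_{\pi(i)\pi(j)}\quad(\pi\in S_n),\qquad\tau_{ij}E_{ij}=E_{ij},
\]
and put $D_{ij}=I-E_{ij}$. Suppose that $0<\gamma\le1$, and that $\frac1n\sum_{i<j}\|D_{ij}f\|^2\ge\gamma\|f\|^2$ for every $S_n$-invariant $f\in\cH$. Then, for every weighted graph $G$ on $[n]$ and every $f\in\cH$,
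\[
\sum_{i<j}a_{ij}\|D_{ij}f\|^2\ge\frac{\gamma}{110}\,\lambda(G)\|f\|^2.
\]
\end{thm}

Theorem \ref{thm:graph} applies to the functions of mean zero in any exchangeable system in which pairs are resampled subject to symmetric conservation laws. For example, Kac's model with conservation of both energy and momentum has a uniform gap on the complete graph \cite{CGL}, and so its gap on any graph is at least a constant times $\lambda(G)$.

We record two consequences of Theorem \ref{thm:main}.

\begin{corollary}\label{cor}
Let $w\in\cW(d,b)$ and $u\in\cO$.
\begin{enumerate}
\item Consider the bridge $0=h_0,h_1,\dots,h_n=nu$ in $\R^d$ with density proportional to $\prod_k w(h_k-h_{k-1})$. The Gibbs sampler that resamples each of $h_1,\dots,h_{n-1}$ at rate one has a gap between $2c(1-\cos\frac\pi n)$ and $1-\cos\frac\pi n$.
\item If $V(x)-\kappa|x|^2/2$ is convex for some $\kappa>0$, then, for every connected $G$ and every smooth $f\in L^2(\nu_{n,u})$,
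\[
\Var(f)\le\frac{e^{4b}}{2c\kappa\lambda(G)}\sum_{i<j}a_{ij}\,\E|\nabla_if-\nabla_jf|^2.
\]
\end{enumerate}
\end{corollary}

The first part extends the order of the gap found in \cite{CLL} to vector spins and non-convex potentials. For $d=1$ and smooth potentials, the second part is known \cite{Cap03,MO}.

\section{Background results}\label{sec:background}

Unless we say otherwise, $c$ and $C$ denote positive constants that depend only on $d$ and $b$ and may change from line to line. The same goes for the constants in $O(\cdot)$, and for the threshold in the phrase ``$n$ large''.

For $w\in\cW(d,b)$, let $\Lambda(\theta)=\log\int e^{\theta\cdot x}w(x)\,dx$, and let $\Lambda^*(v)=\sup_\theta(\theta\cdot v-\Lambda(\theta))$. The first lemma collects what we need about exponential tilts of $w$. Its second part is a form of the self-concordance of $\Lambda^*$, cf.\ \cite{BE}.

\begin{lemma}\label{lem:tilt}
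For every $v\in\cO$ there is a unique $\theta$ such that the probability density $\rho_v(x)=e^{\theta\cdot x-\Lambda(\theta)}w(x)$ has mean $v$. Let $\Sigma(v)$ be its covariance matrix, and put $|z|_v=(z\cdot\Sigma(v)^{-1}z)^{1/2}$. There is $c_1=c_1(d,b)\in(0,1]$ such that the following holds.
\begin{enumerate}
\item $\rho_v(v+z)\le C(\det\Sigma(v))^{-1/2}e^{-c|z|_v}$ for all $z\in\R^d$.
\item If $|z|_v\le c_1$, then $v+z\in\cO$, $\frac12\Sigma(v)\le\Sigma(v+z)\le2\Sigma(v)$, and
\begin{equation}\label{eq:taylor}
\tfrac14|z|_v^2\le\Lambda^*(v+z)-\Lambda^*(v)-\nabla\Lambda^*(v)\cdot z\le|z|_v^2.
\end{equation}
\end{enumerate}
\end{lemma}

Replacing $w$ by $\rho_u$ does not change $\nu_{n,u}$, and the class $\cW(d,b)$ is invariant under affine changes of variable. We may therefore assume, when convenient, that $u=0$ and that $w$ is a probability density with mean zero and identity covariance. We then say that $w$ is {\it normalized}. In this case $\Lambda^*\ge0$, $\Lambda^*(0)=0$ and $\nabla\Lambda^*(0)=0$.

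The second lemma is a local limit theorem. Since $\psi$ is only measurable, we state it for a smooth approximation of the density.

\begin{lemma}\label{lem:llt}
Let $w$ be normalized, and let $g_m$ be its $m$-fold convolution. There are smooth real functions $\tilde g_m$ such that, for $m$ large,
\begin{gather*}
\|g_m-\tilde g_m\|_\infty\le Ce^{-cm},\qquad\tilde g_m(0)\ge cm^{-d/2},\\
\|\nabla^k\tilde g_m\|_\infty\le Cm^{-(d+k)/2},\qquad\|\nabla^k(\tilde g_{m+1}-\tilde g_m)\|_\infty\le Cm^{-(d+k+2)/2},\qquad0\le k\le3.
\end{gather*}
\end{lemma}

Both lemmas are proved in Appendix \ref{app}. We also use the following two theorems.

\begin{thm}[Caputo, Liggett and Richthammer \cite{CLR}]\label{thm:CLR}
For every connected weighted graph $G$ on $[n]$, and every $F:S_n\to\R$ with $\sum_\pi F(\pi)=0$,
\[
\frac12\sum_{i<j}a_{ij}\sum_{\pi\in S_n}\big(F(\pi\tau_{ij})-F(\pi)\big)^2\ge\lambda(G)\sum_{\pi\in S_n}F(\pi)^2.
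\]
\end{thm}

\begin{thm}[Harris' theorem, in the form of {\cite[Theorems 1.2 and 1.3]{HM}}]\label{thm:harris}
Let $P$ be a Markov kernel with invariant probability measure $\nu$, and let $U\ge0$ be a measurable function. Suppose that $PU\le(1-\eta)U+M$, and that $P(x,\cdot)\ge\alpha\mu$ whenever $U(x)\le R$. Here $\eta,\alpha\in(0,1)$, $R>2M/\eta$, and $\mu$ is a probability measure. Then there are $\beta<1$, depending only on $\eta,M,R,\alpha$, and $C'<\infty$, such that
\[
\Big|P^jf(x)-\int f\,d\nu\Big|\le C'\beta^j(1+U(x))\qquad\text{for all }j\ge1\text{ and }|f|\le1.
\]
\end{thm}

\section{Outline for the proofs of Theorems \ref{thm:main}, \ref{thm:kernel} and \ref{thm:graph}}

Let $\Gamma_n$ be the infimum of $\gap(G,w,u)$ over all $w\in\cW(d,b)$ and $u\in\cO$, where $G$ is the complete graph on $[n]$ with unit weights. The proof has three steps.

\medskip
\noindent{\bf Step I:} We estimate the spectrum of $\K_n$. On a window of size $n^{1/4}$, its kernel differs from a kernel that sees only affine functions by $O(n^{-3/2})$ in the Hilbert--Schmidt norm (Lemma \ref{lem:bulk}). Outside the window, two spins cannot each be typical given the other (Lemma \ref{lem:typical}). Together these give Theorem \ref{thm:kernel}.

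\medskip
\noindent{\bf Step II:} We show that $\Gamma_n>0$ for each fixed $n$ (Lemma \ref{lem:fixed}). Step I allows us to pass from $n-1$ spins to $n$ spins with a summable loss (Lemma \ref{lem:induction}). Hence $\Gamma_n\ge cn$.

\medskip
\noindent{\bf Step III:} We split a function into its symmetrization and a remainder. The remainder is controlled by Theorem \ref{thm:CLR} (Lemma \ref{lem:nonsym}). The symmetrization is controlled by the updates along a single well-chosen matching (Lemmas \ref{lem:matching} and \ref{lem:sym}). This gives Theorem \ref{thm:graph}.

\medskip
The three steps are carried out in Sections \ref{sec:kernel}, \ref{sec:complete} and \ref{sec:graph}, and are assembled in Section \ref{sec:proofs}.

\section{The spectrum of the two-spin operator}\label{sec:kernel}

\subsection{General statements}
The measure $\nu_{n,u}$ is exchangeable, and so $\K_n$ is a self-adjoint contraction. We first identify its linear eigenfunctions.

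\begin{lemma}\label{lem:linear}
We have $\K_n1=1$ and $\E[x_2-u\mid x_1]=-(x_1-u)/(n-1)$.
\end{lemma}

\begin{proof}
Given $x_1$, the vectors $x_2-u,\dots,x_n-u$ are exchangeable, and their sum is $-(x_1-u)$.
\end{proof}

If $w$ is normalized, then $x_1$ and $(x_1,x_2)$ have the densities
\begin{equation}\label{eq:marginals}
p(x)=w(x)\frac{g_{n-1}(-x)}{g_n(0)},\qquad p(x,y)=w(x)w(y)\frac{g_{n-2}(-x-y)}{g_n(0)}.
\end{equation}
Thus $\K_n$ is the integral operator on $L^2(p)$ with kernel
\begin{equation}\label{eq:kernel}
K_n(x,y)=\frac{g_n(0)\,g_{n-2}(-x-y)}{g_{n-1}(-x)\,g_{n-1}(-y)}.
\end{equation}

\begin{lemma}\label{lem:marginal}
For $n$ large and every $u\in\cO$, we have $p\le C\rho_u$. Consequently, $\nu_{n,u}(|x_1-u|_u>t)\le Ce^{-ct}$ for all $t>0$.
\end{lemma}

\begin{proof}
We may assume that $w$ is normalized. By Lemma \ref{lem:llt}, $\|g_{n-1}\|_\infty\le Cg_n(0)$. Now use \eqref{eq:marginals} and Lemma \ref{lem:tilt}(1).
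\end{proof}

For the rest of this section $w$ is normalized, and we put
\[
t:=n^{1/4},\qquad\mathcal B:=\{(x,y):|x|\le3t,\ |y|\le3t\}.
\]

\subsection{The kernel inside the window}

\begin{lemma}\label{lem:bulk}
For $n$ large there are a number $A=O(1)$ and a $d\times d$ matrix $B=O(1/n)$ such that, for $(x,y)\in\mathcal B$,
\[
\big|K_n(x,y)-A(1+x\cdot By)\big|\le Cn^{-3/2}(1+|x|+|y|)^3.
\]
\end{lemma}

\begin{proof}
Let $F(x)=\tilde g_{n-2}(-x)/\tilde g_{n-2}(0)$. By Lemma \ref{lem:llt}, $F(0)=1$ and $\|\nabla^kF\|_\infty\le Cn^{-k/2}$ for $k\le3$. Hence, on the ball $|x|\le6t$, we have $F=1+O(n^{-1/4})$ and $\nabla^k\log F=O(n^{-k/2})$ for $k=2,3$.

The function $\tilde g_{n-1}(-x)-\tilde g_{n-1}(0)F(x)$ vanishes at the origin. It can be written as
\[
(\tilde g_{n-1}-\tilde g_{n-2})(-x)-(\tilde g_{n-1}-\tilde g_{n-2})(0)\,F(x),
\]
so its gradient is $O(n^{-(d+3)/2})$. Therefore, for $|x|\le6t$,
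\begin{align*}
g_{n-2}(-x)&=\tilde g_{n-2}(0)F(x)\big(1+O(n^{-3/2})\big),\\
g_{n-1}(-x)&=\tilde g_{n-1}(0)F(x)\big(1+O(n^{-3/2}(1+|x|))\big).
\end{align*}
Put $A=g_n(0)\tilde g_{n-2}(0)/\tilde g_{n-1}(0)^2$, which is $O(1)$. By \eqref{eq:kernel},
\[
K_n(x,y)=A\,\frac{F(x+y)}{F(x)F(y)}\Big(1+O\big(n^{-3/2}(1+|x|+|y|)\big)\Big)\qquad\text{on }\mathcal B.
\]
With $B=\nabla^2\log F(0)$, Taylor's formula gives
\[
\log\frac{F(x+y)}{F(x)F(y)}=x\cdot By+O\big(n^{-3/2}(|x|+|y|)^3\big).
\]
Both terms on the right are bounded on $\mathcal B$, and $(x\cdot By)^2\le Cn^{-3/2}|x||y|$ there. Exponentiating proves the lemma.
\end{proof}

\subsection{The kernel outside the window}

Put $m=n-1$. Given $x_1=x$, the other spins have law $\nu_{m,v}$, where $v=-x/m$ almost surely lies in $\cO$. We say that $y$ is {\it typical for} $x$ if $v\in\cO$ and $|y-v|_v\le t$. By Lemma \ref{lem:marginal}, applied to $\nu_{m,v}$,
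\begin{equation}\label{eq:atypical}
\nu_{n,0}\big(x_2\text{ is not typical for }x_1\mid x_1\big)\le Ce^{-ct}\qquad\text{almost surely}.
\end{equation}
When $x$ is of order $n$ we have no upper bound on $\Sigma(v)$, so a typical $y$ may be very large. The next lemma shows that this cannot happen in both directions at once.

\begin{lemma}\label{lem:typical}
Let $n$ be large. If $y$ is typical for $x$ and $x$ is typical for $y$, then $(x,y)\in\mathcal B$.
\end{lemma}

\begin{proof}
Put $v=-x/m$ and $v'=-y/m$, and let
\[
z=\frac{v-y}{m}=v'+\frac vm,\qquad z'=\frac{v'-x}{m}=v+\frac{v'}m,\qquad s=\frac{t}{c_1m}.
\]
For $n$ large we have $1/m\le s\le1/8$. By assumption, $|z/s|_v\le c_1$ and $|z'/s|_{v'}\le c_1$. So the points $v\pm z/s$ lie in $\cO$, and by \eqref{eq:taylor} the sum of the values of $\Lambda^*$ at these two points is at most $2\Lambda^*(v)+2$. The same holds for $v'\pm z'/s$. Since $\Lambda^*\ge0$, the points
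\[
q=v-z/s,\qquad q'=v'+z'/s
\]
satisfy $\Lambda^*(q)\le2\Lambda^*(v)+2$ and $\Lambda^*(q')\le2\Lambda^*(v')+2$.

We have $sq'=v+(s+\frac1m)v'$ and $sq=(s-\frac1m)v-v'$. Eliminating $v'$ gives
\[
\Big(1+s^2-\frac1{m^2}\Big)v=s\,q'+s\Big(s+\frac1m\Big)q.
\]
Thus $v$ is a convex combination of $q'$, $q$ and $0$, in which $q'$ and $q$ have coefficients at most $s$. By the convexity of $\Lambda^*$,
\[
\Lambda^*(v)\le2s\big(\Lambda^*(v)+\Lambda^*(v')+2\big).
\]
By symmetry the same bound holds for $\Lambda^*(v')$. Adding the two bounds yields $\Lambda^*(v)+\Lambda^*(v')\le16s$.

By \eqref{eq:taylor} at the origin and convexity, $\Lambda^*\ge c_1^2/4$ outside the ball of radius $c_1$. For $n$ large we have $16s<c_1^2/4$, and so $|v|,|v'|\le c_1$. Lemma \ref{lem:tilt}(2) now gives $\Sigma(v)\le2I$, whence $|y|\le|v|+\sqrt2\,t\le3t$. In the same way, $|x|\le3t$.
\end{proof}

\subsection{The remaining spectrum}

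\begin{lemma}\label{lem:rest}
Let $n$ be large, and let $f,h\in L^2(p)$ be unit vectors orthogonal to the affine functions. Then $|\langle f,\K_nh\rangle|\le Cn^{-3/2}$.
\end{lemma}

\begin{proof}
We split $\langle f,\K_nh\rangle=\E[f(x_1)h(x_2)]$ according to whether $(x_1,x_2)\in\mathcal B$. Let $\mathcal A$ be the event that $x_2$ is not typical for $x_1$. By the Cauchy--Schwarz inequality and \eqref{eq:atypical},
\[
\E\big[|f(x_1)h(x_2)|\one_{\mathcal A}\big]\le\E\big[f(x_1)^2\one_{\mathcal A}\big]^{1/2}\le Ce^{-ct}.
\]
The same bound holds with the two spins interchanged. By Lemma \ref{lem:typical}, the complement of $\mathcal B$ therefore contributes at most $Ce^{-ct}$.

Let $K^0(x,y)=A(1+x\cdot By)$. By orthogonality, $f(x)h(y)K^0(x,y)$ has integral zero with respect to $p(x)p(y)\,dx\,dy$. Hence the contribution of $\mathcal B$ equals
\[
\iint f(x)h(y)\Big[(K_n-K^0)\one_{\mathcal B}-K^0\one_{\mathcal B^c}\Big](x,y)\,p(x)p(y)\,dx\,dy.
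\]
In absolute value, this is at most the Hilbert--Schmidt norm of the kernel in square brackets. Since $p(x)\le Ce^{-c|x|}$, Lemma \ref{lem:bulk} bounds that norm by $Cn^{-3/2}+Ce^{-ct}$.
\end{proof}

\section{The gap on the complete graph}\label{sec:complete}

\subsection{A fixed number of spins}
The aim of this subsection is the following lemma. Its content lies in the uniformity over $w$ and $u$, which is built into the definition of $\Gamma_n$.

\begin{lemma}\label{lem:fixed}
We have $\Gamma_n>0$ for every $n\ge2$.
\end{lemma}

In this subsection constants may also depend on $n$. We begin with two reductions. Removing $\psi$ changes the density of $\nu_{n,u}$ by a factor between $e^{-2nb}$ and $e^{2nb}$. Both $\Var(f)$ and $\|D_{ij}f\|^2$ are squared distances from $f$ to spaces of functions that do not depend on $\psi$. Hence, as in \cite{HoS}, the gap changes by a factor of at most $e^{4nb}$, and we may assume that $\psi=0$. Next, after translating and subtracting a supporting affine function from $V$, we may assume that $u=0$ and $V\ge V(0)=0$. The subtraction affects neither $\nu_{n,0}$ nor its conditional laws.

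On the space $\{x:\sum_ix_i=0\}$, define
\[
U(x)=\sum_{i=1}^nV(x_i),\qquad Q_R=\{x:U(x)\le R\}.
\]
The set $Q_R$ is convex and contains $0$, and $Q_{\ell R}\subset\ell Q_R$ for $\ell\ge1$. By Jensen's inequality, applying a doubly stochastic $n\times n$ matrix to $x$ does not increase $U$. Let $P$ be the Markov kernel on $\{U<\infty\}$ that resamples a uniformly chosen pair.

Let $A_{ij}$ be the doubly stochastic matrix that replaces $x_i$ and $x_j$ by their midpoint. An update of this pair sends $x$ to $A_{ij}x+y^{ij}$, where $y^{ij}$ has entries $y$ at $i$, $-y$ at $j$, and $0$ elsewhere. The vector $y\in\R^d$ has density proportional to $e^{-\Phi}$, where
\[
\Phi(y)=U(A_{ij}x+y^{ij})-U(A_{ij}x).
\]
The function $\Phi$ is even and convex, with $\Phi(0)=0$. The set $T=\{\Phi\le1\}$ has finite positive volume $|T|$, and $\{\Phi\le\ell\}\subset\ell T$ for $\ell\ge1$. Therefore $e^{-1}|T|\le\int e^{-\Phi}\le\int(1+\Phi)e^{-\Phi}\le C|T|$, and so
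\begin{equation}\label{eq:onestep}
\E\,\Phi(y)\le C,\qquad\mathbb P(y\in\eps T)\ge c\,\eps^d\quad(0<\eps\le1).
\end{equation}

\begin{lemma}\label{lem:contract}
For every $\delta\in(0,1)$ there are $N\ge1$ and $c_\delta>0$, depending only on $\delta,n,d$, such that $P^N(x,\delta Q_R)\ge c_\delta$ for all $R\ge1$ and $x\in Q_R$.
\end{lemma}

\begin{proof}
The product of all the $A_{ij}$, in a fixed order, is a doubly stochastic matrix with positive entries. Its powers converge to the matrix $J$ with all entries $1/n$. So there is a sequence of pairs whose matrices $A_1,\dots,A_N$ satisfy
\[
A_N\cdots A_1=(1-\tfrac\delta2)J+\tfrac\delta2A'
\]
with $A'$ doubly stochastic. Since $Jx=0$, we get $A_N\cdots A_1x\in\frac\delta2Q_R$.

Let $\eps=\delta/(2N(N+1))$. By \eqref{eq:onestep}, with probability at least some $c_\delta>0$, the chain $x=x^{(0)},x^{(1)},\dots$ updates these pairs in order, and has $y\in\eps T$ at each of the $N$ steps. On this event $U$ increases by at most $1$ at each step, and
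\[
x^{(k)}=(1-\eps)A_kx^{(k-1)}+\eps z^{(k)}\qquad\text{with }z^{(k)}\in Q_{R+N}\subset(N+1)Q_R.
\]
Iterating this relation gives $x^{(N)}\in\frac\delta2Q_R+\eps N(N+1)Q_R=\delta Q_R$.
\end{proof}

\begin{lemma}\label{lem:minor}
For every $R\ge1$ there are $N'\ge1$ and $\alpha>0$, depending only on $R,n,d$, and a probability measure $\mu$, such that $P^{N'}(x,\cdot)\ge\alpha\mu$ for all $x\in Q_R$.
\end{lemma}

\begin{proof}
Let $S=\{y\in\R^d:V(y)+V(-y)\le1\}$. This is a symmetric convex set of finite positive volume, and $V\le\ell$ on $\ell S$ for $0\le\ell\le1$. We claim that, for $\ell\ge1$,
\begin{equation}\label{eq:S}
x\in Q_\ell\quad\Longrightarrow\quad x_i-x_j\in n\ell S\ \text{ and }\ x_i\in n\ell S\quad\text{for all }i,j.
\end{equation}
Indeed, since the coordinates of $\tau_{ij}x$ sum to zero, $-\tau_{ij}x$ is the sum of the $n-1$ non-trivial cyclic shifts of $\tau_{ij}x$. Hence $(x_i-x_j)^{ij}=x-\tau_{ij}x$ lies in $nQ_\ell\subset n\ell Q_1$, which is the first assertion. The second follows from $x_i=\frac1n\sum_j(x_i-x_j)$.

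By \eqref{eq:S}, $\int e^{-U(A_{ij}x+y^{ij})}dy\le C|S|$ for every $x$. So when a pair $(i,j)$ is updated, the new value of $x_i$ has density at least $c/|S|$ wherever the new configuration lies in $Q_1$.

Apply Lemma \ref{lem:contract} with $\delta=1/(2n^2R)$. By \eqref{eq:S}, with probability at least $c_\delta$, all the coordinates lie in $S/(2n)$ after $N$ steps. From there, let the chain update the pairs $(1,2),(2,3),\dots,(n-1,n)$ in this order, setting $x_1,\dots,x_{n-1}$ to arbitrary values in $S/(2n)$. Each configuration along the way has $n-1$ coordinates in $S/(2n)$, and the remaining one in $(n-1)S/(2n)$. It therefore lies in $Q_1$. Thus the final $(x_1,\dots,x_{n-1})$ has density at least $c|S|^{-(n-1)}$ on $(S/(2n))^{n-1}$. We may take $N'=N+n-1$, and take for $\mu$ the uniform distribution on this set.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:fixed}]
Apply Lemma \ref{lem:contract} with $\delta=1/2$ and $R=\max(U(x),1)$. With probability at least $c_{1/2}$ we have $U(x^{(N)})\le\frac12U(x)+\frac12$. In any case, $U(x^{(N)})$ is at most $U(x)$ plus the sum of the values of $\Phi(y)\ge0$ over the $N$ steps. By \eqref{eq:onestep},
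\[
P^NU\le(1-\eta)U+M,
\]
where $\eta=c_{1/2}/2$ and $M$ depend only on $n$ and $d$. It follows that $P^{jN}U\le(1-\eta)U+M/\eta$ for all $j\ge1$.

Now apply Lemma \ref{lem:minor} with $R=1+2M/\eta^2$, and let $N''\ge N'$ be a multiple of $N$. Then $P^{N''}$ satisfies the hypotheses of Theorem \ref{thm:harris}, with $M/\eta$ in place of $M$ and $\mu P^{N''-N'}$ in place of $\mu$. Since $U$ is $\nu_{n,0}$-integrable, there is $\beta=\beta(n,d)<1$ such that
\[
\sup_j\,\beta^{-j}\langle f,P^{jN''}f\rangle<\infty
\]
for every bounded $f$ of mean zero. We finish as in \cite{RR}. The operator $P$ is an average of orthogonal projections, so it is self-adjoint and positive semidefinite. The last bound then shows that the spectral measure of $f$ is supported in $[0,\beta^{1/N''}]$. Bounded functions are dense, and $\sum_{i<j}D_{ij}=\binom n2(I-P)$. Hence the gap is at least $\binom n2(1-\beta^{1/N''})$.
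\end{proof}

\subsection{Adding one spin}
The next lemma is the induction of \cite{CCL}, whose short proof we include.

\begin{lemma}\label{lem:induction}
Let $n\ge3$. Suppose that, for all $w$ and $u$, the operator $\K_n$ has norm at most $\eps_n$ on the orthogonal complement of the affine functions. Then
\[
\frac{\Gamma_n}{n}\ge(1-2\eps_n)\frac{\Gamma_{n-1}}{n-1}.
\]
\end{lemma}

\begin{proof}
Let $f$ have mean zero, and put $f_k(x_k)=\E[f\mid x_k]$. Given $x_k$, the other spins form a canonical ensemble of size $n-1$. Each pair avoids $n-2$ of the indices $k$, and so
\begin{equation}\label{eq:ind}
(n-2)\sum_{i<j}\|D_{ij}f\|^2\ge\Gamma_{n-1}\sum_{k=1}^n\big(\|f\|^2-\|f_k\|^2\big).
\end{equation}
Write $f_k=\bar f+f_k'$ in $L^2(p)$, where $\bar f=\frac1n\sum_kf_k$. Then
\[
\Big\|\sum_kf_k(x_k)\Big\|^2=n\big\langle\bar f,(I+(n-1)\K_n)\bar f\big\rangle+\sum_k\big\langle f_k',(I-\K_n)f_k'\big\rangle.
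\]
By Lemma \ref{lem:linear}, we have $-\frac1{n-1}-\eps_n\le\K_n\le\eps_n$ on the functions of mean zero. Hence the right-hand side is at most $\Theta\sum_k\|f_k\|^2$, where $\Theta=1+\frac1{n-1}+(n-1)\eps_n$. Since $\sum_k\|f_k\|^2=\langle f,\sum_kf_k(x_k)\rangle$, the Cauchy--Schwarz inequality gives $\sum_k\|f_k\|^2\le\Theta\|f\|^2$. By \eqref{eq:ind},
\[
\Gamma_n\ge\frac{n-\Theta}{n-2}\,\Gamma_{n-1}=\frac n{n-1}\Big(1-\frac{(n-1)^2}{n(n-2)}\,\eps_n\Big)\Gamma_{n-1}.
\]
It remains to note that $(n-1)^2\le2n(n-2)$.
\end{proof}

\section{From the complete graph to a general graph}\label{sec:graph}

In this section we work under the hypotheses of Theorem \ref{thm:graph}, and assume that $\lambda:=\lambda(G)>0$. Fix $f\in\cH$, and put
\[
\cE=\sum_{i<j}a_{ij}\|D_{ij}f\|^2,\qquad g=\frac1{n!}\sum_{\pi\in S_n}\pi f,\qquad h=f-g.
\]
Since $(I-\tau_{ij})E_{ij}=0$, we have
\begin{equation}\label{eq:swap}
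\|f-\tau_{ij}f\|\le2\|D_{ij}f\|.
\end{equation}

\subsection{The non-symmetric part}

\begin{lemma}\label{lem:nonsym}
We have $\|h\|^2\le2\cE/\lambda$.
\end{lemma}

\begin{proof}
The vectors $\pi h$, $\pi\in S_n$, sum to zero. Apply Theorem \ref{thm:CLR} to each coordinate of $\pi\mapsto\pi h$ in an orthonormal basis of their span, and add the results. This gives $\lambda\|h\|^2\le\frac12\sum_{i<j}a_{ij}\|h-\tau_{ij}h\|^2$. As $h-\tau_{ij}h=f-\tau_{ij}f$, the lemma follows from \eqref{eq:swap}.
\end{proof}

\subsection{The symmetric part}

Transpositions can be used to bring two distant sites together before an update, as in \cite{Sas}. Doing this for all pairs of sites would require long paths in $G$. We do it only for the pairs of one matching, which need not be edges of $G$, and for these, paths of length two are enough.

\begin{lemma}\label{lem:matching}
There is a set $\mathcal M$ of at least $n/3$ disjoint pairs in $[n]$ such that $\sum_{e\in\mathcal M}\|D_ef\|^2\le20\,\cE/\lambda$.
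\end{lemma}

\begin{proof}
Let $d_j=\sum_ia_{ij}$. Testing $L$ on the centered indicator of $j$ gives $d_j\ge(1-\frac1n)\lambda\ge\lambda/2$. For each $j$, choose $i(j)\ne j$ that minimizes $\|D_{ij}f\|$. Then
\[
\sum_j\|D_{i(j)j}f\|^2\le\sum_j\frac1{d_j}\sum_ia_{ij}\|D_{ij}f\|^2\le\frac{4\cE}{\lambda}.
\]
The pairs $\{i(j),j\}$ cover $[n]$. A minimal subfamily that still covers $[n]$ is a vertex-disjoint union of stars, each with at least one leaf.

In each star, divide the leaves into pairs, and if one leaf is left over, pair it with the center. This uses at least two thirds of the vertices of the star, so we obtain a matching $\mathcal M$ with at least $n/3$ pairs. If $j$ and $k$ are leaves of a star with center $i$, then $D_{jk}=\tau_{ij}D_{ik}\tau_{ij}$. By \eqref{eq:swap},
\[
\|D_{jk}f\|^2\le\big(\|D_{ik}f\|+2\|D_{ij}f\|\big)^2\le5\big(\|D_{ik}f\|^2+\|D_{ij}f\|^2\big).
\]
Each edge of each star is used at most once, and the lemma follows.
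\end{proof}

\begin{lemma}\label{lem:sym}
We have $\|g\|^2\le108\,\cE/(\gamma\lambda)$.
\end{lemma}

\begin{proof}
Sums over $e$ run over all pairs in $[n]$, unless indicated otherwise. The operator $H=\frac1n\sum_eD_e$ commutes with $S_n$, and $H\ge\gamma$ on the invariant vectors. So there is an invariant $\varphi$ with $H\varphi=g$ and $\|\varphi\|\le\|g\|/\gamma$. Put $v_e=D_e\varphi$, so that $\sum_ev_e=ng$ and $\pi v_e=v_{\pi(e)}$. In particular, neither $\alpha:=\|v_e\|^2$ nor $\langle g,v_e\rangle$ depends on $e$. Summing each of them over $e$ gives
\begin{equation}\label{eq:alpha}
\alpha=\frac{2\langle\varphi,g\rangle}{n-1}\le\frac{2\|g\|^2}{\gamma(n-1)},\qquad\langle g,v_e\rangle=\frac{2\|g\|^2}{n-1}.
\end{equation}

Let $\mathcal M$ be the matching of Lemma \ref{lem:matching}, let $k=|\mathcal M|$, and put $F=\sum_{e\in\mathcal M}v_e$. We estimate the inner products of $F$ with $f$ and with $h$. First, since $D_ev_e=v_e$,
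\begin{equation}\label{eq:fF}
|\langle f,F\rangle|=\Big|\sum_{e\in\mathcal M}\langle D_ef,v_e\rangle\Big|\le(k\alpha)^{1/2}(20\,\cE/\lambda)^{1/2}.
\end{equation}

Next, put $y_e=\one_{\mathcal M}(e)-k/\binom n2$ and $Y_i=\sum_{e\ni i}y_e$. These are the centered indicators of $\mathcal M$ and of the set of vertices covered by $\mathcal M$, respectively. Hence $\sum_ey_e=0$, $\sum_ey_e^2\le k$ and $\sum_iY_i^2\le2k$. Since $h$ is orthogonal to $\sum_ev_e=ng$, we have $\langle h,F\rangle=\langle h,\sum_ey_ev_e\rangle$.

The inner product $\langle v_e,v_{e'}\rangle$ depends only on $|e\cap e'|$. Denote it by $\alpha_1$ if $|e\cap e'|=1$ and by $\alpha_0$ if $e\cap e'=\emptyset$, using the value $0$ for a case that does not occur. Then $|\alpha_0|,|\alpha_1|\le\alpha$, and
\[
\langle v_e,v_{e'}\rangle=\alpha_0+(\alpha_1-\alpha_0)|e\cap e'|+(\alpha-2\alpha_1+\alpha_0)\one_{e=e'}.
\]
Consequently,
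\[
\Big\|\sum_ey_ev_e\Big\|^2=(\alpha_1-\alpha_0)\sum_iY_i^2+(\alpha-2\alpha_1+\alpha_0)\sum_ey_e^2\le8k\alpha.
\]
Together with Lemma \ref{lem:nonsym}, this gives
\begin{equation}\label{eq:hF}
|\langle h,F\rangle|\le4(k\alpha)^{1/2}(\cE/\lambda)^{1/2}.
\end{equation}

Since $g=f-h$, it follows from \eqref{eq:alpha}, \eqref{eq:fF} and \eqref{eq:hF} that
\[
\frac{2k}{n-1}\|g\|^2=\langle g,F\rangle\le(\sqrt{20}+4)\Big(\frac{2k}{\gamma(n-1)}\Big)^{1/2}\|g\|\,(\cE/\lambda)^{1/2}.
\]
The lemma follows, because $(\sqrt{20}+4)^2\le72$ and $(n-1)/(2k)\le3/2$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:kernel} and \ref{thm:graph}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
The first part is Lemma \ref{lem:linear}. Being self-adjoint, $\K_n$ therefore preserves the orthogonal complement of the affine functions. For $n$ large, the second part follows from Lemma \ref{lem:rest}. For the remaining $n$ it follows from $\|\K_n\|\le1$, after increasing $C$.
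\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
There is nothing to prove if $\lambda(G)=0$. Otherwise, by Lemmas \ref{lem:nonsym} and \ref{lem:sym},
\[
\|f\|^2=\|g\|^2+\|h\|^2\le\frac{110\,\cE}{\gamma\lambda(G)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The upper bound is \eqref{eq:upper}. By Theorem \ref{thm:kernel}, Lemma \ref{lem:induction} applies with $\eps_n=Cn^{-3/2}$. Choose $n_0\ge2$ so that $\sum_{n>n_0}2\eps_n\le1/2$. Then $\Gamma_n/n\ge\Gamma_{n_0}/(2n_0)$ for all $n\ge n_0$. By Lemma \ref{lem:fixed}, the numbers $\Gamma_2,\dots,\Gamma_{n_0}$ are positive. Hence there is $\gamma=\gamma(d,b)\in(0,1]$ such that $\Gamma_n\ge\gamma n$ for all $n\ge2$.

Let $\cH$ be the space of functions of mean zero in $L^2(\nu_{n,u})$, with $S_n$ permuting the spins. The function $E_{ij}f$ depends only on the spins other than $x_i$ and $x_j$, so it is fixed by $\tau_{ij}$. Thus Theorem \ref{thm:graph} applies, and gives the lower bound with $c=\gamma/110$.
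\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For the first part, put $x_k=h_k-h_{k-1}$. Resampling $h_k$ is the same as resampling $(x_k,x_{k+1})$. So Theorem \ref{thm:main} applies with $G$ the path on $[n]$, for which $\lambda(G)=2(1-\cos\frac\pi n)$.

For the second part, condition on the spins other than $x_i$ and $x_j$, and write $x_i=v+y$ and $x_j=v-y$. The potential of $y$ is the sum of a $2\kappa$-strongly convex function and a function of oscillation at most $4b$. By the Brascamp--Lieb inequality \cite{BL} and the perturbation argument of \cite{HoS}, its Poincar\'e constant is at most $e^{4b}/(2\kappa)$. Hence $\|D_{ij}f\|^2\le\frac{e^{4b}}{2\kappa}\E|\nabla_if-\nabla_jf|^2$, and we apply Theorem \ref{thm:main}.
\end{proof}

\section{Conclusion}

For all bounded perturbations of convex potentials, the conservative Gibbs sampler on any weighted graph relaxes at the rate of its linear observables, up to a factor that depends only on $d$ and $b$. The potential enters only through the gap on the complete graph, and there the main input is the separation between the linear eigenfunctions of the two-spin kernel and the rest of its spectrum.

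Our argument gives a very small constant $c(d,b)$, and for gamma weights the results of \cite{KQS,CQS} are more precise. We do not know whether $c(d,0)$ can be chosen independently of $d$.

Finally, Theorem \ref{thm:main} does not extend as stated to integer-valued spins. Take the log-concave weights $w(0)=1$ and $w(\pm1)=\eps$ on $\{-1,0,1\}$, with $u=0$ and $a_{ij}=1/n$, so that $\lambda(G)=1$. As $\eps\to0$, the indicator of $\{x\ne0\}$ has variance asymptotic to $n(n-1)\eps^2$ and Dirichlet form asymptotic to $(n-1)\eps^2$. The gap is therefore at most $1/n+o(1)$. Theorem \ref{thm:graph} still applies to such systems, and reduces the problem of a lower bound to the complete graph.

\appendix

\section{Proofs of Lemmas \ref{lem:tilt} and \ref{lem:llt}}\label{app}

We use the following standard fact \cite{LV,Kl}. A log-concave probability density on $\R^d$ with mean zero and identity covariance is bounded by $Ce^{-c|x|}$, with constants that depend only on $d$. In particular, every log-concave function with a finite positive integral decays exponentially.

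\begin{proof}[Proof of Lemma \ref{lem:tilt}]
By this exponential decay, the set $\{\Lambda<\infty\}$ is open. On it, $\Lambda$ is smooth and strictly convex, and $\nabla\Lambda$ and $\nabla^2\Lambda$ are the mean and the covariance of the tilted density. Let $v\in\cO$. The function $\Lambda(\theta)-\theta\cdot v$ is lower semicontinuous. It tends to infinity with $|\theta|$, because $w$ is bounded below near $v$. So it has a unique minimizer, which is the unique solution of $\nabla\Lambda(\theta)=v$. By the inverse function theorem, $\Lambda^*$ is smooth on $\cO$, with $\nabla^2\Lambda^*(v)=\Sigma(v)^{-1}$.

To prove (1) and (2), we may assume that $v=0$, $w=\rho_v$ and $\Sigma(v)=I$. The log-concave probability density proportional to $e^{-V}$ lies between $e^{-2b}w$ and $e^{2b}w$. Hence its covariance lies between $e^{-2b}I$ and $e^{2b}I$, and its mean has length at most $e^b$. The fact above now gives (1).

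By (1), the third derivatives of $\Lambda$ are bounded by $C$ on a ball of radius $c$ around the origin. Hence $\|\nabla^2\Lambda(\theta)-I\|\le1/2$ for $|\theta|\le2c_1$, with a suitable $c_1\in(0,1]$. If $|z|\le c_1$, then $\theta\mapsto\theta-\nabla\Lambda(\theta)+z$ is a contraction of this ball into itself. At its fixed point $\nabla\Lambda(\theta)=z$. Thus $z$ is the mean of a density on $\cO$, so $z\in\cO$, and $\Sigma(z)=\nabla^2\Lambda(\theta)$ lies between $\frac12I$ and $2I$. Taylor's formula on the segment from $0$ to $z$ gives \eqref{eq:taylor}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:llt}]
Let $\phi$ be the characteristic function of $w$. By Lemma \ref{lem:tilt}(1), $w(x)\le Ce^{-c|x|}$. Hence $\int|\phi|^2\le C$, and there is $\delta=\delta(d,b)>0$ such that
\begin{equation}\label{eq:char}
\log\phi(\xi)=-\tfrac12|\xi|^2+O(|\xi|^3),\qquad|\phi(\xi)|\le e^{-|\xi|^2/4},\qquad|\phi(\xi)-1|\le|\xi|^2\qquad(|\xi|\le\delta).
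\end{equation}

We claim that $|\phi(\xi)|\le1-c$ for $|\xi|\ge\delta$. Write $|\phi(\xi)|=\int\cos(\xi\cdot x+\vartheta)w(x)\,dx$ with a suitable $\vartheta$. The ball $|x|\le\sqrt{2d}$ has $w$-measure at least $1/2$. The part of this ball on which the cosine exceeds $1-\eta$ has volume at most $C\sqrt\eta$, uniformly in $|\xi|\ge\delta$ and $\vartheta$. Since $w\le C$, this part has $w$-measure at most $1/4$ for a suitable $\eta=\eta(d,b)$. So $|\phi(\xi)|\le1-\eta/4$, as claimed.

Now define
\[
\tilde g_m(x)=(2\pi)^{-d}\int_{|\xi|\le\delta}\phi(\xi)^me^{-i\xi\cdot x}\,d\xi.
\]
By Fourier inversion, $\|g_m-\tilde g_m\|_\infty\le(1-c)^{m-2}\int|\phi|^2\le Ce^{-cm}$. The bounds on the derivatives follow by differentiating under the integral and using the last two estimates in \eqref{eq:char}. Finally, the substitution $\xi\mapsto\xi/\sqrt m$ and the first two estimates in \eqref{eq:char} give $\tilde g_m(0)=(2\pi m)^{-d/2}(1+O(m^{-1/2}))$.
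\end{proof}

\end{document}
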